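\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=2.6cm]{geometry}
\allowdisplaybreaks

\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{rema}[prop]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Per}{\mathcal{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}

\title{The Riemannian Penrose inequality for convex cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C\subset\R^n$, $n\geq 3$, be a convex polyhedral cone that occupies the fraction $\Theta$ of the unit sphere. We study spin manifolds $(M,g)$ with polyhedral boundary that are asymptotic to $C$ and satisfy M.~Gromov's comparison conditions: the scalar curvature is non-negative, the faces are mean-convex, and the dihedral angles do not exceed those of $C$. We prove that the mass $m$ and the area of the horizon $\Sigma$ satisfy
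$$
m\geq \frac12\,\Theta^{\frac1{n-1}}\left(\frac{|\Sigma|}{\omega_{n-1}}\right)^{\frac{n-2}{n-1}},
$$
with equality only for the part of the Schwarzschild exterior that lies in $C$. This was known for $\R^n$ and, in dimensions less than eight, for half-spaces. A general cone cannot be reduced to $\R^n$ by doubling. Instead, we find an explicit deformation of $g$, built from the solution of one elliptic equation, that lowers the mass by the Penrose term and respects the comparison conditions. The same method gives the sharp Penrose inequality for spin manifolds asymptotic to a Ricci-flat cone with a parallel spinor.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\geq 3$ and let $C\subset\R^n$ be a closed convex polyhedral cone with non-empty interior. We allow $C=\R^n$. We write $\bar g$ for the Euclidean metric, $\omega_{n-1}$ for the area of the unit sphere $S^{n-1}$, and
$$
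\Theta(C)=\omega_{n-1}^{-1}\,|C\cap S^{n-1}|.
$$

A \emph{polyhedral manifold} $M$ is a closed connected subset of a smooth $n$-manifold that, in a suitable chart around each of its points, is a convex polyhedral cone with non-empty interior. The closures of the strata of codimension one and two are the \emph{faces} and the \emph{edges} of $M$. The union of the strata of codimension at least three is denoted by $Z$. We require each face $F$ to be the zero set of a smooth function $\rho_F\leq0$ on $M$ with $d\rho_F\neq0$ along $F$. Given a smooth Riemannian metric $g$ on $M$, let $\nu(F,g)$ be the outward unit normal of $F$ and $H(F,g)$ its tangential divergence. The \emph{exterior angle} $\vartheta(E,g)\in(0,\pi)$ along an edge $E$ is the angle between the outward normals of the two adjacent faces. The dihedral angle is $\pi-\vartheta(E,g)$.

We call $(M,g)$ \emph{asymptotic to $C$} if the complement of a compact set is diffeomorphic to $\{x\in C:|x|>1\}$ and if, in this chart, $\gamma=g-\bar g$ satisfies
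\begin{equation}\label{decay}
|\gamma|+|x|\,|\partial\gamma|+|x|^2\,|\partial^2\gamma|=O(|x|^{-\tau})\qquad\text{for some }\tau>\tfrac{n-2}{2}.
\end{equation}
We also ask that $R(g)$, $H(F,g)$, and $\vartheta(E,g)-\vartheta(E,\bar g)$ be integrable over the end, its faces, and its edges. The chart is fixed throughout. The \emph{mass} is
\begin{equation}\label{mass}
m(g)=\frac{1}{2\,(n-1)\,\omega_{n-1}}\lim_{r\to\infty}\bigg(\int_{C\cap\{|x|=r\}}(\Div\gamma-d\operatorname{tr}\gamma)(\partial_r)-\sum_F\int_{F\cap\{|x|=r\}}\gamma(\nu(F,\bar g),\partial_r)\bigg),
\end{equation}
where all operations are Euclidean. The limit exists by \eqref{flux identity} below. For $C=\R^n$, this is the ADM mass. For a half-space, it is the mass studied by S.~Almaraz, E.~Barbosa, and L.~L.~de Lima \cite{ABDL}.

An \emph{inner boundary} $\Sigma$ is a union of pairwise disjoint compact faces that are orthogonal to all other faces wherever they meet. The other faces are called \emph{lateral}. We assume that each lateral face $F$ is labeled by a vector $N(F)\in S^{n-1}$, and that $N(F)=\nu(F,\bar g)$ in the end if $F$ is unbounded. The labels of compact lateral faces are arbitrary. We say that $(M,g)$ satisfies the \emph{energy conditions} if the following hold.
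\begin{itemize}
\item[$\circ$] $R(g)\geq0$ in $M$.
\item[$\circ$] $H(F,g)\geq0$ on each face, including those of $\Sigma$.
\item[$\circ$] $\vartheta(E,g)\geq\angle(N(F),N(F'))$ along each edge $E$ between lateral faces $F$ and $F'$.
\end{itemize}
If the lateral faces and their edges correspond to those of $C$, the last condition says that the dihedral angles of $(M,g)$ are at most those of $C$.

Given $\Omega\subset M$ of finite volume, let $\Per(\Omega,g)$ be the perimeter of $M\setminus\Omega$ in the complement of the lateral faces. The part of the boundary of $M\setminus\Omega$ that lies on $\Sigma$ is counted, so $\Per(\emptyset,g)=|\Sigma|_g$. The \emph{enclosing area} is
$$
\A(M,g)=\inf\nolimits_\Omega\Per(\Omega,g).
$$
We call $\Sigma$ a \emph{horizon} if it is non-empty, minimal, and strictly outer-minimizing, i.e., $\Per(\Omega,g)>|\Sigma|_g$ whenever $\Omega$ has positive volume. In this case, $\A(M,g)=|\Sigma|_g$. The model is the \emph{Schwarzschild cone}
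\begin{equation}\label{Schwarzschild}
\Big(\big\{x\in C:|x|^{n-2}\geq\tfrac\mu2\big\},\ \big(1+\tfrac\mu2\,|x|^{2-n}\big)^{\frac4{n-2}}\,\bar g\Big),\qquad\mu>0.
\end{equation}
It has mass $\Theta(C)\,\mu$ and a horizon of area $\Theta(C)\,\omega_{n-1}\,(2\,\mu)^{\frac{n-1}{n-2}}$.

For $C=\R^n$, the Riemannian Penrose inequality states that \eqref{Schwarzschild} has least mass for its horizon area. It is due to G.~Huisken and T.~Ilmanen \cite{HI} and H.~L.~Bray \cite{Bray} for $n=3$, to H.~L.~Bray and D.~A.~Lee \cite{BrayLee} for $n\leq7$, and to Y.~Bi and J.~Zhu \cite{BiZhu} in all dimensions; see also \cite{OpenAI}. The case of a three-dimensional half-space with a connected free boundary horizon is due to T.~Koerber \cite{Koerber}. M.~Eichmair and T.~Koerber have extended it as follows; see also \cite{CaiyanLi} for manifolds with further ends.

\begin{thm}[{\cite[Corollary 10 and Theorem 12]{EK}}]\label{EK thm}
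Let $3\leq n\leq7$ and let $(M,g)$ be the region outside the outermost minimal hypersurface $\Sigma$ in an asymptotically flat half-space with non-negative scalar curvature and mean-convex boundary. Then
$$
m(g)\geq2^{-\frac n{n-1}}\,\big(\omega_{n-1}^{-1}\,|\Sigma|_g\big)^{\frac{n-2}{n-1}},
$$
with equality only for a Schwarzschild half-space.
\end{thm}

The proof of Theorem \ref{EK thm} doubles $(M,g)$ and appeals to the case $C=\R^n$. This approach is confined to cones that tile $\R^n$ by reflections. It does not apply even to a wedge in $\R^3$, unless the opening angle is $\pi$ divided by an integer.

The same obstacle is familiar from M.~Gromov's comparison theory for Riemannian polyhedra \cite{Gromov}. There, reflection reduces the case of the cube to the rigidity of the torus. Other polyhedra have required new methods, which have been developed by C.~Li \cite{ChaoLi}, by J.~Wang, Z.~Xie, and G.~Yu \cite{WXY,WXY3}, and by S.~Brendle \cite{Brendle}, among others. These results are counterparts of the positive mass theorem. They suggest that the Penrose inequality should not depend on reflection symmetry either.

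\subsection*{Outline of our results}
We show that the Penrose inequality holds for every convex polyhedral cone and in every dimension.

\begin{thm}\label{main thm}
Let $n\geq3$ and let $(M,g)$ be a spin polyhedral manifold asymptotic to $C$, with inner boundary $\Sigma$, that satisfies the energy conditions. Then
\begin{equation}\label{RPI}
m(g)\geq\frac12\,\Theta(C)^{\frac1{n-1}}\left(\frac{\A(M,g)}{\omega_{n-1}}\right)^{\frac{n-2}{n-1}}.
\end{equation}
\end{thm}

Equality holds for the Schwarzschild cones. This property characterizes them.

\begin{thm}\label{rigidity thm}
In the setting of Theorem \ref{main thm}, suppose that $\Sigma$ is a horizon and that equality holds in \eqref{RPI}. Then $(M,g)$ is isometric to a Schwarzschild cone \eqref{Schwarzschild}.
\end{thm}

Orientable $3$-manifolds are spin. For example, we obtain the following.

\begin{coro}
Let $(M,g)$ be an orientable polyhedral $3$-manifold with horizon $\Sigma$ that is asymptotic to a wedge of opening angle $\alpha\in(0,\pi]$ and satisfies the energy conditions. Then
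$$
m(g)\geq\sqrt{\frac{\alpha\,|\Sigma|_g}{32\,\pi^2}},
$$
with equality only for a Schwarzschild wedge.
\end{coro}

\begin{rema}
In these results, $\Sigma$ may be disconnected, the corners need not be simple, and the dihedral angles may be obtuse. They may also be strictly smaller than those of $C$. The spin assumption is used only in Sections \ref{pmt section} and \ref{rigidity section}. We have not been able to remove it.
\end{rema}

\begin{rema}\label{regularity remark}
Theorem \ref{main thm} also holds if $g$ is continuous on $M$ and smooth away from a compact subset of $Z$; see the end of Section \ref{reduction section}. This is relevant because free boundary minimal hypersurfaces need not be smooth where they meet an edge; cp.~\cite{EdelenLi}.
\end{rema}

The method does not require the asymptotic cone to be flat. Let $(C,\bar g)$ be the cone over a closed connected Riemannian manifold $L$ of dimension $n-1$, let $|x|$ be the distance to its vertex, and let $\Theta(C)=|L|/\omega_{n-1}$. If $\bar g$ is Ricci-flat, then \eqref{decay}, \eqref{mass}, and \eqref{Schwarzschild} make sense as before. The metrics \eqref{Schwarzschild} are now slices of the black holes with Einstein horizon studied by G.~Gibbons and S.~Hartnoll \cite{GH}.

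\begin{thm}\label{holonomy thm}
Let $(M,g)$ be a spin manifold of dimension $n\geq 3$ with compact boundary $\Sigma$ that is asymptotic to such a cone. Assume that the induced spin structure of the end carries a non-zero $\bar g$-parallel spinor. If $R(g)\geq0$ and $H(\Sigma,g)\geq0$, then \eqref{RPI} holds. If $\Sigma$ is a horizon and equality holds, then $(M,g)$ is isometric to \eqref{Schwarzschild}.
\end{thm}

\begin{rema}
With the appropriate spin structure, Theorem \ref{holonomy thm} covers cones with holonomy $SU(n/2)$, $Sp(n/4)$, $G_2$, or $Spin(7)$, as well as $\mathbb{C}^{n/2}/\Gamma$ where $\Gamma\subset SU(n/2)$ acts freely on the sphere. In the last case, it sharpens the positive mass theorem of M.~Dahl \cite{Dahl}.
\end{rema}

\subsection*{Outline of the proof}
Suppose first that the lateral boundary is smooth. Given $u_0>1$ and $\delta>0$, we find a function $u$ of linear growth, with $u=u_0$ on $\Sigma$ and zero Neumann data on the lateral boundary, such that
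\begin{equation}\label{PDE}
\Div(u^{1-n}\,Y)=0\qquad\text{where}\qquad Y=\frac{\nabla u}{\sqrt{|\nabla u|^2+\delta^2}}.
\end{equation}
This is a variant of the elliptic regularization of inverse mean curvature flow in \cite{HI,Marquardt}. The Geroch monotonicity formula rests on the Gauss--Bonnet theorem and is not available to us. In its place, we consider the metric
\begin{equation}\label{deformation}
\hat g=(1-q)^{\frac{n}{(n-1)(n-2)}}\,\big(1-q\,|Y|^2\big)^{\frac1{n-1}}\left(g+\frac{q\,Y^\flat\otimes Y^\flat}{1-q\,|Y|^2}\right)\qquad\text{where}\qquad q=u^{2-n}.
\end{equation}
Our main observation is that a positive multiple of $R(\hat g)$ equals $R(g)$ plus non-negative terms; see Lemma \ref{curvature lemma}. The condition on the lateral boundary is preserved as well, and that on $\Sigma$ is preserved up to an error of order $\delta$. Meanwhile, the mass drops by an amount that is determined by the conserved flux of $u^{1-n}\,Y$. As $\delta\searrow0$ and $u_0\searrow1$, this amount becomes at least the right-hand side of \eqref{RPI}. Thus \eqref{RPI} follows from a positive mass theorem for $\hat g$. Stretching a metric along a gradient goes back to the use of the Jang equation in \cite{SchoenYau}; see also \cite{BrayKhuri}. We have not found the deformation \eqref{deformation} in the literature.

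To deal with the corners, we round them off. The angle condition then turns into an inequality $H\geq|dN|_{\rm tr}$ for a map $N$ from the boundary to the sphere, up to small errors. This inequality and the associated boundary condition for the Dirac operator come from \cite{Lott,WXY,Brendle}. We combine them with E.~Witten's argument \cite{Witten}. We have no control of the curvature near $Z$. This region is screened off by a large conformal factor, in the spirit of the treatment of singular sets in \cite{BHHSZ,KWW}, and by a Callias potential as in the work of S.~Cecchini and R.~Zeidler \cite{CZ}.

In the case of equality, we compare the mass with the capacity of $\Sigma$, following \cite{Bray}. We then obtain two Ricci-flat metrics conformal to $g$, as in the argument of G.~Bunting and A.~K.~M.~Masood-ul-Alam \cite{BM}.

Throughout, we abbreviate
$$
k=n-1,\qquad\beta=\frac{n-2}{n-1},\qquad\omega=\omega_{n-1},\qquad f_-=\max\{-f,0\}.
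$$
Positive constants $c$ and $K$ may change from line to line.

\section{Reduction to smooth boundary and conformally flat ends}\label{reduction section}

In this section, $(M,g)$ is as in Theorem \ref{main thm}. We approximate it by manifolds with smooth lateral boundary that satisfy the energy conditions up to errors that are small in a weak sense. Let $M^\circ$ be the complement in $M$ of all edges. Note that $M^\circ\cap Z=\emptyset$.

We first specify a neighborhood of $Z$ in which we will not keep track of curvature. Given a large integer $j$, let $d_j$ be the $g$-distance to the compact set $Z\setminus\{|x|>5\,j\}$, with $d_j=\infty$ if $Z=\emptyset$. Since $Z$ has codimension at least $3$ and $\beta<1$, there is $\zeta_j\in(0,1/j)$ with
\begin{equation}\label{zeta}
\zeta_j\int_{\{d_j<2\}}d_j^{-2-\beta}\leq\frac1j.
\end{equation}
We choose $s_j>0$ with $2\,s_j<1/j$ and a non-increasing, locally Lipschitz function $\Lambda_j$ on $(2\,s_j,\infty)$ that vanishes on $[1,\infty)$, is at most $1/j$ on $[1/j,\infty)$, tends to infinity at $2\,s_j$, and satisfies
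\begin{equation}\label{profile}
|\Lambda_j'|\leq\frac{\zeta_j}{j}\quad\text{on }[\tfrac12,1]\qquad\text{and}\qquad|\Lambda_j'(s)|\leq\frac{\zeta_j^{1/\beta}}{j\,s}\,\Lambda_j(s)^2\quad\text{on }(2\,s_j,\tfrac12].
\end{equation}
To do so, take $\Lambda_j$ linear with small slope on $[1/2,1]$ and continue it with equality in the second condition. The solution blows up at a positive value of $s$ because $1/s$ is not integrable at $0$. Let
$$
B_j=\{d_j\leq s_j\}.
$$

Given a map $N$ from a hypersurface to a sphere, let $|dN|_{\rm tr}$ be the sum of the singular values of $dN$. Given a measure $\sigma\geq0$ on $M$, let
$$
\|\sigma\|=\sigma(M)+\sup\left\{\int w^2\,d\sigma:w\in C_c^\infty(M)\text{ and }\int_M|\nabla w|^2\leq1\right\}.
$$
Here and below, compactly supported functions need not vanish on the boundary. We call a sequence $(M_j,g_j,N_j)$ \emph{admissible} if it has the following properties.
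\begin{itemize}
\item[$\circ$] The domains $M_j\subset M$ are uniformly Lipschitz in the sense of Appendix \ref{Lipschitz appendix}. The metrics $g_j$ on $M_j$ are uniformly equivalent to $g$.
\item[$\circ$] $\partial M_j$ is the union of $\Sigma_j=\Sigma\cap M_j$ and a smooth hypersurface $T_j$. These meet orthogonally along their common boundary. The metric $g_j$ is $C^1$, and it is smooth away from $\Sigma_j\cap T_j$.
\item[$\circ$] $N_j$ is a smooth map to $S^{n-1}$, defined near the closure of $T_j\setminus B_j$ in $T_j$.
\item[$\circ$] Outside a compact set, $(M_j,g_j)$ is isometric to the end of $(C_j,U_j^{4/(n-2)}\,\bar g)$ and $N_j$ is the Euclidean Gauss map. Here, $C_j$ is a convex cone whose boundary is smooth away from the origin, $\Theta(C_j)\to\Theta(C)$, and $U_j$ is harmonic with zero Neumann data and tends to $1$.
\item[$\circ$] $\|\sigma_j\|\to0$, where $\sigma_j$ is the restriction to $M_j\setminus B_j$ of
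$$
R(g_j)_-\,dv+\big(H(T_j,g_j)-|dN_j|_{\rm tr}\big)_-\,da|_{T_j}+H(\Sigma_j,g_j)_-\,da|_{\Sigma_j}.
$$
\end{itemize}
By separation of variables, $U_j=1+\frac12\,\mu_j\,|x|^{2-n}+o(|x|^{2-n})$, with corresponding estimates for all derivatives. We call $m_j=\Theta(C_j)\,\mu_j$ the mass of $g_j$. The enclosing area $\A(M_j,g_j)$ is defined with $T_j$ as the lateral boundary.

We will use that, for a metric $h$ and $\tilde h=U^{4/(n-2)}\,h$,
\begin{equation}\label{conformal}
\begin{aligned}
U^{\frac{n+2}{n-2}}\,R(\tilde h)&=R(h)\,U-4\,\beta^{-1}\,\Delta_hU,\\
U^{\frac n{n-2}}\,(H-|dN|_{\rm tr})(\tilde h)&=(H-|dN|_{\rm tr})(h)\,U+2\,\beta^{-1}\,\partial_\nu U.
\end{aligned}
\end{equation}
In particular, since $C_j$ is convex, $R(g_j)=0$ and $H(T_j,g_j)=|dN_j|_{\rm tr}$ outside a compact set.

\begin{prop}\label{reduction}
There is an admissible sequence with smooth metrics $g_j$ such that $m_j\to m(g)$. Near each compact subset of $M^\circ$, we have $M_j=M$ and $N_j=N(F)$ on every lateral face $F$ for $j$ large. Moreover, there, $g_j$ is conformal to $g$ for $j$ large and converges to $g$ smoothly.
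\end{prop}

\begin{proof}
Let $h=\bar g+\gamma$ satisfy \eqref{decay} and let $\mathbb U=\Div\gamma-d\operatorname{tr}\gamma$. Up to terms quadratic in $\gamma$,
\begin{align*}
R(h)&=\Div\mathbb U,\\
2\,H(F,h)&=-\mathbb U(N(F))-\Div_F\big(\gamma(N(F),\,\cdot\,)|_F\big),\\
2\,(\vartheta(E,h)-\vartheta(E,\bar g))&=\gamma(N(F),\eta)+\gamma(N(F'),\eta'),
\end{align*}
where $\eta$ and $\eta'$ are the outward conormals along $E$ of the adjacent faces $F$ and $F'$. Let $I(r)$ be the expression in parentheses in \eqref{mass}. By the divergence theorem,
\begin{equation}\label{flux identity}
I(r_2)-I(r_1)=\int R(h)+2\sum_F\int_FH(F,h)+2\sum_E\int_E\big(\vartheta(E,h)-\vartheta(E,\bar g)\big)+O(r_1^{n-2-2\tau}),
\end{equation}
where the integrals are taken over $\{r_1\leq|x|\leq r_2\}$.

\emph{Step 1: Flattening the end.} Let $A_j=\{j/2\leq|x|\leq3\,j\}$. Let $\chi$ be a cut-off function at scale $j$ that equals $1$ for $|x|\leq j$ and $0$ for $|x|\geq2\,j$. Let $\chi_1$ be one that is supported in $A_j$ and equals $1$ for $j\leq|x|\leq2\,j$. Let $h=\bar g+\chi\,(g-\bar g)$ in the end and $h=g$ elsewhere. In $A_j$,
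\begin{equation}\label{angle error}
\vartheta(E,h)-\vartheta(E,\bar g)=\chi\,\big(\vartheta(E,g)-\vartheta(E,\bar g)\big)+O(j^{-2\tau}).
\end{equation}
By \eqref{flux identity} and our integrability assumptions,
\begin{equation}\label{source}
\int\chi_1\,R(h)+2\sum_F\int_F\chi_1\,H(F,h)\to-2\,k\,\omega\,m(g).
\end{equation}

By \eqref{angle error}, the angle condition fails by at most $O(j^{-2\tau})$. To correct this, let $d=\min\{|x|,d_j\}$. For each unbounded edge $E$, choose a constant symmetric tensor $\Gamma_E$ that increases $\vartheta(E,\bar g)$ to first order. Distinct edges $E$ and $E'$ satisfy $\dist(\,\cdot\,,E)+\dist(\,\cdot\,,E')\geq c\,d$ in $A_j$. Hence there are smooth functions $\chi_E\geq0$ on $A_j$ with $|\partial^i\chi_E|\leq K\,d^{-i}$ for $i\leq2$ that equal $1$ on $E\cap\{d\geq s_j/2\}$ and vanish on the other edges and near $Z$. If $K_0$ is a large constant, then
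$$
h'=h+K_0\,j^{-2\tau}\,\chi_1\sum_E\chi_E\,\Gamma_E
$$
satisfies the angle condition wherever $d_j\geq s_j/2$. In $A_j$,
\begin{equation}\label{Hardy errors}
R(h')=R(h)+O(j^{-2\tau}\,d^{-2})\qquad\text{and}\qquad H(F,h')=H(F,h)+O(j^{-2\tau}\,d^{-1}).
\end{equation}

\emph{Step 2: Rounding.} We normalize the functions $\rho_F$ of the lateral faces as follows. Outside a fixed compact set, $\rho_F=\langle N(F),x\rangle/|x|$ if $F$ is unbounded and $\rho_F=-1$ otherwise. We also arrange that $\partial_\nu\rho_F=0$ on $\Sigma$. Indeed, by orthogonality, $\partial_\nu\rho_F$ vanishes on $F\cap\Sigma$. It is therefore a smooth multiple of $\rho_F$ on $\Sigma$, and it suffices to multiply $\rho_F$ by a positive function.

With $\Psi$ as in Appendix \ref{rounding appendix} and $\varepsilon_j>0$ small, let
$$
M_j=\Big\{\sum_{F\text{ lateral}}\Psi(\rho_F/\varepsilon_j)\leq1\Big\}.
$$
At each point of $\partial M$, there is an open cone of directions in which all $\rho_F$ that vanish at this point decrease strictly. Thus the lateral boundary $T_j$ is smooth and the domains $M_j$ are uniformly Lipschitz. By our normalization, $T_j$ is orthogonal to $\Sigma$.

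In the end, $M_j$ is a cone $C_j$. This cone is convex. Indeed, the set of $(x,t)\in C\times(0,\infty)$ with $\sum\Psi(\langle N(F),x\rangle/(\varepsilon_j\,t))\leq1$ is closed under addition and under decreasing $t$. It remains to use that $|x+x'|\leq|x|+|x'|$.

We extend each label $N(F)$ to a smooth map to $S^{n-1}$ near $F$ that, outside a fixed compact set, is the normalized Euclidean gradient of $\rho_F$. If $\varepsilon_j$ is small, then, away from $\{d_j\leq 3\,s_j/4\}\cup\{|x|>4\,j\}$, the hypersurface $T_j$ consists of pieces of faces and of thin strips along the edges. We let $N_j=N(F)$ on the former and define $N_j$ by Lemma \ref{rounding} on the latter. For $|x|\geq3\,j$, we let $N_j$ be the Gauss map. The two definitions agree where both apply. By Lemma \ref{rounding}, $(H-|dN_j|_{\rm tr})(h')$ is bounded below on the strips independently of $\varepsilon_j$. By Lemma \ref{small measures}, the strips contribute at most $1/j$ to $\|\sigma_j\|$ if $\varepsilon_j$ is small enough.

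\emph{Step 3: Conformal correction.} Let $0\leq\chi_2\leq1$ be a smooth function on $T_j$ that is supported where $T_j$ coincides with a face. We choose it equal to $1$ on $T_j\cap A_j$ outside a set whose area tends to zero with $\varepsilon_j$. The errors on this set are treated like those on the strips. Let $v$ be the decaying weak solution on $(M_j,h')$ of
$$
4\,\beta^{-1}\,\Delta v=\chi_1\,R(h),\qquad2\,\beta^{-1}\,\partial_\nu v=-\chi_1\,\chi_2\,H(F,h)\text{ on }T_j,\qquad\partial_\nu v=0\text{ on }\Sigma_j.
$$
It is smooth away from $\Sigma_j\cap T_j$. By \eqref{Green}, $|v|\leq K\,j^{-\tau}$. Let $\chi_0$ be a fixed cut-off function that is supported in the end and equals $1$ near infinity. We define
$$
g_j=(1+\chi_0\,v)^{\frac4{n-2}}\,h'.
$$

Note that $R(h)\geq0$ and $H(F,h)\geq0$ where $\chi_1\neq1$. By \eqref{conformal} and \eqref{Hardy errors}, the remaining part of $\sigma_j$ in $A_j$ is at most $K\,j^{-2\tau}\,(d^{-2}\,dv+d^{-1}\,da)$. By Lemma \ref{small measures}, its norm is $O(j^{n-2-2\tau})$. On the support of $\nabla\chi_0$, the remaining part is at most $K\,(|v|+|\nabla v|)\,dv+K\,|v|\,da$. Its norm is $O(j^{-\tau})$, since $\int|\nabla v|^2\,w^2\leq4\int v^2\,|\nabla w|^2$ for all $w$ with compact support disjoint from $A_j$. Thus $\|\sigma_j\|\to0$.

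Finally, integrating the equation for $v$, we obtain
$$
2\,k\,\omega\,m_j=-\int_{M_j}\chi_1\,R(h)-2\int_{T_j}\chi_1\,\chi_2\,H(F,h).
$$
By \eqref{source}, $m_j\to m(g)$ if $\varepsilon_j\to0$ sufficiently fast.
\end{proof}

\begin{lem}\label{area lemma}
Let $M_j$ be as in Proposition \ref{reduction}. Let $g_j'$ be metrics on $M_j$ that are uniformly equivalent to $g$ and converge to $g'$ locally uniformly away from the lateral faces. Then $\liminf\A(M_j,g_j')\geq\A(M,g')$.
\end{lem}

\begin{proof}
Choose $\Omega_j\subset M_j$ with $\Per(\Omega_j,g_j')\leq\A(M_j,g_j')+1/j$. By the relative isoperimetric inequality, these sets have bounded volume. A subsequence converges in $L^1_{loc}$ to a set of finite volume. We conclude by the lower semicontinuity of perimeter.
\end{proof}

In the situation of Remark \ref{regularity remark}, we begin Step 1 by replacing $g$ with a smooth metric in $\{d_j<s_j/2\}$. The condition that $\Sigma$ be orthogonal to the lateral faces is linear in the inverse metric. It can therefore be maintained, along with uniform equivalence, by a partition of unity. The rest of the proof of Theorem \ref{main thm} is unchanged.

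\section{A regularization of inverse mean curvature flow}\label{PDE section}

In this section and the next, $(M,g,N)$ denotes one member of an admissible sequence, with the index suppressed. We assume that $g$ is smooth and that $\Sigma\neq\emptyset$. Thus $\partial M=\Sigma\cup T$, and the end is that of a smooth convex cone $C$ with parameter $\mu$. We write $r=|x|$.

Let $u>0$ be a smooth function and let $Y$ be as in \eqref{PDE}. Where $\nabla u\neq0$, a prime denotes the derivative in the direction $\nabla u/|\nabla u|$, and $H$ is the mean curvature of the level sets with respect to this normal. Let
\begin{equation}\label{notation}
y=\log|\nabla u|,\qquad s=\frac{|\nabla u|}{u},\qquad z=1-|Y|^2,\qquad\xi=(\log|Y|)'=z\,y'.
\end{equation}
Then
\begin{equation}\label{level form}
u^k\,\Div(u^{-k}\,Y)=|Y|\,(H+\xi-k\,s).
\end{equation}

\begin{prop}\label{existence}
Let $u_0>1$ and $\delta\in(0,1]$. There is a solution $u\geq u_0$ of \eqref{PDE} with $u=u_0$ on $\Sigma$ and $\partial_\nu u=0$ on $T$. It is $C^2$ on $M$ and smooth away from $\Sigma\cap T$. There is $c_\delta>0$ such that $u=c_\delta\,r+o(r)$, with corresponding estimates for all derivatives, and
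\begin{equation}\label{slope}
\liminf_{\delta\searrow0}\,\Theta(C)\,\omega\,c_\delta^{-k}\geq u_0^{-k}\,\A(M,g).
\end{equation}
\end{prop}

\begin{proof}
Equation \eqref{PDE} is equivalent to
\begin{equation}\label{nondivergence}
a^{il}\,\nabla^2_{il}u=k\,u^{-1}\,|\nabla u|^2\qquad\text{where}\qquad a^{il}=g^{il}-Y^i\,Y^l.
\end{equation}

\emph{Step 1: Barriers.} For every positive multiple of $r+\sqrt r$, we have
$$
H+\xi-k\,s\geq\big(\tfrac k2-\tfrac14\big)\,r^{-3/2}-O(r^{-2}).
$$
These functions satisfy the Neumann condition. They are strict subsolutions for $r\geq r_0$, where $r_0$ depends neither on $\delta$ nor on the multiple. Let $c_0=u_0/(r_0+\sqrt{r_0})$.

Since $\Sigma$ is orthogonal to $T$, it has a smooth defining function $\rho\geq0$ with $\partial_\nu\rho=0$ on $T$. Let $\rho_0>0$ be small and $\lambda\geq1$. On $\{\rho<\rho_0\}$, the function $\lambda\,(1-\rho/\rho_0)^{-1}$ satisfies $s\geq c/\rho_0$, $z\leq1/2$, $H=O(1)$, and $\xi=z\,(2\,s+O(1))$. Since $k\geq2$, it is a strict supersolution.

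We truncate $M$ at $r=L>r_0$. Consider a solution $u$ whose value on $\{r=L\}$ is a constant $c_1\,(L+\sqrt L)\geq u_0$ with $c_1\leq c_0$. By the maximum principle, $u$ lies between its two Dirichlet values. A strict barrier cannot touch $u$ from the forbidden side at an interior point. Since both functions have zero Neumann data, the same is true on $T$ away from the Dirichlet boundary. Sliding the barriers by varying the multiples, we obtain
\begin{equation}\label{barriers}
u\geq c_1\,(r+\sqrt r)\quad\text{for }r_0\leq r\leq L\qquad\text{and}\qquad u\leq u_0\,(1-\rho/\rho_0)^{-1}\quad\text{for }\rho<\rho_0.
\end{equation}
In particular, $s\leq K$ on $\Sigma$ and $s\leq K/L$ on $\{r=L\}$.

\emph{Step 2: Gradient estimate.} Let $t=\log u$ and $S=|\nabla t|^2$, so that $a^{il}\,\nabla^2_{il}t=(k-z)\,S$. Let $A(T)$ be the second fundamental form of $T$. We fix a smooth function $\chi>0$, comparable to $r$ in the end, such that $|\nabla\chi|+\chi\,|\nabla^2\chi|\leq K$ and $\partial_\nu\chi<-|A(T)|\,\chi$ on $T$. We claim that
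\begin{equation}\label{gradient}
\chi^2\,S\leq K,
\end{equation}
with $K$ independent of $\delta$, $L$, and $c_1$.

By Step 1, this holds on the Dirichlet boundary. Since $\partial_\nu S\leq2\,|A(T)|\,S$ on $T$, it remains to consider a positive interior maximum of $\chi^2\,S$. At such a point,
$$
|\nabla S|\leq K\,\chi^{-1}\,S,\qquad|\nabla^2t(Y,\,\cdot\,)|\leq K\,\chi^{-1}\,\sqrt S,\qquad a^{il}\,\nabla^2_{il}S\leq K\,\chi^{-2}\,S.
$$
Since $Y=(S+\delta^2\,e^{-2t})^{-1/2}\,\nabla t$, we also have $\nabla_{\nabla t}Y=z\,S\,Y+O(\chi^{-1}\sqrt S)$. Differentiating the equation gives
\begin{align*}
\tfrac12\,a^{il}\,\nabla^2_{il}S={}&a^{il}\,\langle\nabla_i\nabla t,\nabla_l\nabla t\rangle+\operatorname{Ric}(\nabla t,\nabla t)+(k-z)\,\langle\nabla t,\nabla S\rangle\\
&+2\,S\,\langle Y,\nabla_{\nabla t}Y\rangle+2\,\nabla^2t(Y,\nabla_{\nabla t}Y).
\end{align*}
The trace of $\nabla^2t$ along the level set is at least $S-K\,\chi^{-1}\sqrt S$. Hence the first term on the right is at least $S^2/(2\,k)-K\,\chi^{-2}\,S$. The leading part $2\,z\,|Y|^2\,S^2$ of the fourth term is non-negative. We obtain $S^2\leq K\,(\chi^{-1}\,S^{3/2}+\chi^{-2}\,S)$, which implies \eqref{gradient}.

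\emph{Step 3: Existence.} We double the truncated manifold across $T$ using Fermi coordinates and work with even functions. The doubled metric is Lipschitz and the doubled Dirichlet boundary is $C^{2,1}$. By \eqref{gradient}, the divergence form equation \eqref{PDE} is uniformly elliptic for fixed $\delta$ and $L$. This gives a global $C^{1,\alpha}$ estimate \cite{Lieberman}. If $u$ is even and $C^{1,\alpha}$, then, in coordinates, the leading coefficients of \eqref{nondivergence} and the sum of its lower order terms are H\"older continuous. Indeed, they are even, except for the mixed entries of $a^{il}$, which vanish on $T$. Schauder theory gives a $C^{2,\alpha}$ estimate.

We apply the Leray--Schauder theorem \cite[Theorem 11.6]{GT} to the linear equations
$$
a^{il}(\nabla w)\,\nabla^2_{il}u=k\,\max\{w,1\}^{-1}\,\langle\nabla w,\nabla u\rangle,
$$
raising the outer boundary value from $u_0$ to $c_0\,(L+\sqrt L)$. We then let $L\to\infty$. This yields a solution on $M$ that satisfies \eqref{gradient} and $u\geq c_0\,r$ for $r\geq r_0$.

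\emph{Step 4: The flux.} The flux $\Phi$ of $u^{-k}\,Y$ through a regular level set does not depend on the level. Let $u_1>u_0$. By the coarea formula,
$$
(u_1-u_0)\,\Phi=\int_{\{u<u_1\}}u^{-k}\,\langle Y,\nabla u\rangle.
$$
In particular, $\Phi>0$. Using $\langle Y,\nabla u\rangle\geq|\nabla u|-\delta$ and the coarea formula again,
$$
(u_1-u_0)\,\Phi\geq u_1^{-k}\,\big((u_1-u_0)\,\A(M,g)-\delta\,\operatorname{vol}\{u<u_1\}\big).
$$
The volume on the right is bounded independently of $\delta$. Letting $\delta\searrow0$ and then $u_1\searrow u_0$, we find
\begin{equation}\label{flux bound}
\liminf_{\delta\searrow0}\Phi\geq u_0^{-k}\,\A(M,g).
\end{equation}

\emph{Step 5: Asymptotics.} Computing $\Phi$ on $\{r=L\}$ shows that the minimum of $u$ on this set is $O(L)$. By \eqref{gradient}, $u=O(r)$ and $|\nabla u|=O(1)$. By elliptic regularity, the functions $L^{-1}\,u(L\,\cdot\,)$ subconverge smoothly on $C\setminus\{0\}$ as $L\to\infty$. Every limit solves the Euclidean version of \eqref{PDE} with the same $\delta$, has zero Neumann data, and has flux $\Phi$.

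For every $c>0$, the function $c\,r$ is also a Euclidean solution. Its flux
$$
\Theta(C)\,\omega\,c^{1-k}\,(c^2+\delta^2)^{-1/2}
$$
is strictly decreasing in $c$. Let $c$ be the upper or the lower limit of $u/r$ at infinity. Then one of the above limits touches $c\,r$ from one side. By the strong maximum principle and the boundary point lemma, it equals $c\,r$. Hence $c$ is determined by $\Phi$, and $u/r$ has a limit $c_\delta$. Since $\Theta(C)\,\omega\,c_\delta^{-k}\geq\Phi$, estimate \eqref{slope} is a consequence of \eqref{flux bound}.
\end{proof}

\section{A mass-decreasing deformation}\label{deformation section}

Let $u$ be as in Proposition \ref{existence} and let $\hat g$ be given by \eqref{deformation}. We introduce
$$
\kappa=q\,|Y|^2,\qquad w=1-\kappa,\qquad\ell=-\tfrac12\log w,\qquad b=\frac{n}{2\,(n-2)}\log(1-q),\qquad a=\frac{b-\ell}{k}.
$$
Then $\hat g=e^{2a}\,\check g$, where $\check g$ is obtained from $g$ by stretching lengths in the direction of $\nabla u$ by the factor $e^\ell$. The metric $\hat g$ is $C^1$, and it is smooth away from $\Sigma\cap T$. It is equivalent to $g$ with constants that depend only on $n$ and $u_0$. Since $\nabla u$ is normal to $\Sigma$ and tangent to $T$, these hypersurfaces remain orthogonal.

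\begin{lem}\label{curvature lemma}
There holds $e^{2a}\,R(\hat g)\geq R(g)$. More precisely, where $\nabla u\neq0$,
\begin{equation}\label{identity}
\begin{aligned}
e^{2a}\,R(\hat g)={}&R(g)+\kappa\,|\mathring A|^2+p\,(2-\beta\,p)\,|Dy|^2\\
&+\frac{n\,\kappa}{k\,w}\Big(\xi+\frac{n-2}{n}\,q\,z\,Q\Big)^2+\frac{n-2}{n}\,q^2\,Q^2\,z\,(2+\beta\,z).
\end{aligned}
\end{equation}
Here, $D$ is the gradient along the level sets of $u$, $\mathring A$ is their trace-free second fundamental form,
$$
p=\frac{\kappa\,z}{w}\in[0,1),\qquad\text{and}\qquad Q=\frac{n\,s}{2\,(1-q)}.
$$
\end{lem}

\begin{proof}
In the interior of the critical set of $u$, the function $a$ is locally constant and $\hat g=e^{2a}\,g$. By continuity, it suffices to prove \eqref{identity}.

Locally, $g=e^{-2y}\,du^2+\gamma_u$. Let $\Delta$ be the Laplace operator of the level sets. By the Gauss and Riccati equations,
$$
R(g)=R(\gamma_u)-2\,e^{y}\,\Delta e^{-y}-2\,H'-\frac nk\,H^2-|\mathring A|^2.
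$$
The same formula, applied to $\check g=e^{2(\ell-y)}\,du^2+\gamma_u$, gives
\begin{equation}\label{stretch}
R(\check g)-R(g)=-2\,\Delta\ell-2\,|D\ell|^2+4\,\langle D\ell,Dy\rangle+2\,\kappa\,H'+2\,w\,\ell'\,H+\kappa\,\Big(\frac nk\,H^2+|\mathring A|^2\Big).
\end{equation}
Let $f=k\,a'=b'-\ell'$. Note that $k\,Da=-D\ell$. The conformal change contributes
\begin{equation}\label{conf part}
e^{2a}\,R(\hat g)-R(\check g)=2\,\Delta\ell+2\,\langle D\ell-Dy,D\ell\rangle-\beta\,|D\ell|^2-2\,w\,\big(f'+(H-\ell')\,f\big)-\beta\,w\,f^2.
\end{equation}
Since $D\ell=p\,Dy$, the terms in \eqref{stretch} and \eqref{conf part} that involve $D$ or $\Delta$ add up to $p\,(2-\beta\,p)\,|Dy|^2$.

Let $X$ be the sum of the remaining terms other than $\kappa\,|\mathring A|^2$. Set
$$
V=\kappa\,H-w\,f\qquad\text{and}\qquad W=H+f.
$$
Using $\kappa'=-w'=2\,w\,\ell'$, $\ell'=b'-f$, and $\kappa\,H^2+w\,f^2=V^2+\kappa\,w\,W^2$, we obtain
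\begin{equation}\label{X}
X=2\,V'+\frac nk\,V^2+\frac nk\,\kappa\,w\,W^2-2\,w\,b'\,W.
\end{equation}

We now use the equation $H+\xi=k\,s$ from \eqref{level form}. Let
$$
P=\frac{\kappa'}{2\,\kappa}=\xi-\frac{n-2}{n}\,(1-q)\,Q.
$$
Then $H=(1-q)\,Q-P$, $b'=q\,Q$, and $\ell'=\kappa\,P/w$. Consequently,
\begin{equation}\label{VW}
V=-q\,z\,Q\qquad\text{and}\qquad W=Q-P/w.
\end{equation}
Moreover, $z'=-2\,(1-z)\,\xi$ and $(\log(q\,Q))'=y'-\frac2n\,(k-q)\,Q$. It follows that
$$
V'=q\,Q\,\Big((1-2\,z)\,\xi+\frac2n\,z\,(k-q)\,Q\Big).
$$
We insert these expressions into \eqref{X} and express $\xi$ in terms of $P$. The terms that contain $P$ are $2\,\beta\,\kappa\,Q\,P+\frac{n\,\kappa}{k\,w}\,P^2$. Completing the square, we find
$$
X=\frac{n\,\kappa}{k\,w}\Big(P+\frac{n-2}{n}\,w\,Q\Big)^2+q\,Q^2\,X_0,
$$
where
$$
X_0=\frac{2\,(n-2)}{n}\,(1-2\,z)\,(1-q)+\frac4n\,z\,(k-q)+\frac nk\,q\,z^2+\Big(\frac4n\,(1-z)-2\Big)\,w.
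$$
Finally, we substitute $w=1-q+q\,z$. The expression that is squared becomes $\xi+\frac{n-2}{n}\,q\,z\,Q$. In $X_0$, the terms without $q$ cancel, and what remains is $\frac{n-2}{n}\,q\,z\,(2+\beta\,z)$.
\end{proof}

\begin{lem}\label{boundary lemma}
Where $N$ is defined on $T$,
$$
e^a\,(H(T)-|dN|_{\rm tr})(\hat g)\geq(H(T)-|dN|_{\rm tr})(g).
$$
On $\Sigma$, there holds $H(\Sigma,\hat g)_-\leq K\,(H(\Sigma,g)_-+\delta)$, where $K$ depends only on $n$ and $u_0$.
\end{lem}

\begin{proof}
At a critical point of $u$, the metric $\hat g$ agrees to first order with a constant multiple of $g$, and both claims are clear. We may thus assume that $\nabla u\neq0$.

Since $\nabla u$ is tangent to $T$, we have $H(T,\check g)=H(T,g)+\partial_\nu\ell$. Hence
$$
e^a\,H(T,\hat g)=H(T,g)+\partial_\nu(\ell+k\,a)=H(T,g)+\partial_\nu b=H(T,g).
$$
Since $\check g\geq g$, passing from $g$ to $\check g$ does not increase $|dN|_{\rm tr}$. This proves the first claim.

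The hypersurface $\Sigma$ is a level set of $u$ with $H(\Sigma,g)=-H$. Since $w\,W=H-V$,
$$
e^a\,H(\Sigma,\hat g)=-\sqrt w\,W=w^{-1/2}\,(H(\Sigma,g)+V).
$$
By \eqref{VW} and the inequality $z\,|\nabla u|\leq\delta/2$, we have $|V|\leq K\,\delta$.
\end{proof}

\begin{lem}\label{mass lemma}
After a radial change of coordinates,
$$
\hat g=\big(1+\tfrac12\,\hat\mu\,r^{2-n}\big)^{\frac4{n-2}}\,\bar g+o(r^{2-n})\qquad\text{where}\qquad\hat\mu\leq\mu-\tfrac12\,c_\delta^{2-n}.
$$
Corresponding estimates hold for all derivatives.
\end{lem}

\begin{proof}
At infinity, $|Y|^2$ tends to $\lambda=c_\delta^2/(c_\delta^2+\delta^2)<1$. By \eqref{deformation},
$$
\hat g=\bar g+\frac{2\,\mu}{n-2}\,r^{2-n}\,\bar g+(c_\delta\,r)^{2-n}\Big(\lambda\,dr^2-\frac{n+(n-2)\,\lambda}{k\,(n-2)}\,\bar g\Big)+o(r^{2-n}).
$$
The Lie derivative of $\bar g$ along $r^{3-n}\,\partial_r$ is $2\,r^{2-n}\,(\bar g-(n-2)\,dr^2)$. A radial change of coordinates therefore replaces $dr^2$ by $\bar g/(n-2)$ in this expansion. This gives
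\[
\hat\mu=\mu-\frac{n-\lambda}{2\,k}\,c_\delta^{2-n}.\qedhere
\]
\end{proof}

\section{Positivity of mass}\label{pmt section}

In this section, $(M,g)$ is again as in Theorem \ref{main thm}, and $(M_j,g_j,N_j)$ is an arbitrary admissible sequence.

We begin with the boundary condition. Let $\mathbb S$ be the complex spinor module of $\R^n$. We let $v\in\R^n$ and the two further basis vectors of $\R^{n+2}$ act on $\mathbb S\oplus\mathbb S$ by
$$
v\mapsto\begin{pmatrix}v&0\\0&-v\end{pmatrix},\qquad e_{n+1}\mapsto\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad e_{n+2}\mapsto\begin{pmatrix}0&i\\i&0\end{pmatrix}.
$$
This is a skew-Hermitian Clifford action. We consider fields $\psi=(\psi^+,\psi^-)$ of linear maps from $\mathbb S\oplus\mathbb S$ to the spinor bundle. Tangent vectors act on $\psi$ from the left and vectors in $\R^{n+2}$ act from the right. From now on, $D$ is the Dirac operator and inner products are real parts of Hermitian products.

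Given a map $N$ from a smooth boundary to $S^n\subset\R^{n+1}$, we impose
\begin{equation}\label{BC}
\nu\cdot\psi=\psi\cdot N.
\end{equation}
This says that $\psi$ is fixed by the self-adjoint involution $\psi\mapsto-\nu\cdot\psi\cdot N$. This involution commutes with $\nu\,\cdot$ and anticommutes with $\nu\cdot X\,\cdot$ for tangential $X$. Hence \eqref{BC} is a local elliptic boundary condition \cite{BB}, and its adjoint is obtained by replacing $N$ with $-N$.

Let $E_1,\dots,E_k$ be an orthonormal frame of the boundary and let
$$
I=\langle\nabla_\nu\psi+\nu\cdot D\psi,\psi\rangle=-\sum_i\langle E_i\cdot\nu\cdot\nabla_{E_i}\psi,\psi\rangle.
$$
Differentiating \eqref{BC} along the boundary gives $I=-I-H\,|\psi|^2-\sum_i\langle E_i\cdot\psi\cdot dN(E_i),\psi\rangle$. As in \cite{Brendle}, it follows that
\begin{equation}\label{boundary inequality}
\langle\nabla_\nu\psi+\nu\cdot D\psi,\psi\rangle\leq-\tfrac12\,(H-|dN|_{\rm tr})\,|\psi|^2.
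\end{equation}

\begin{prop}\label{pmt}
There holds $\liminf m_j\geq0$.
\end{prop}

\begin{proof}
\emph{Step 1: Smoothing the last corner.} We label $\Sigma_j$ by $e_{n+1}$. Along $\Sigma_j\cap T_j$, both the exterior angle and the angle between the labels equal $\pi/2$. We round off this edge as in Lemma \ref{rounding}. By Lemma \ref{small measures}, the new error has norm at most $1/j$ if the rounding parameter is small. We extend the resulting map over the part of the boundary in $B_j$ as a smooth map to $S^n$. There is no obstruction since the boundary has dimension $n-1$.

We keep the notation $(M_j,g_j,N_j)$ and $\sigma_j$. The boundary and the metric are now smooth, and $\|\sigma_j\|\to0$.

\emph{Step 2: Screening off $B_j$.} Let $f$ be a smooth function with support in $\{d_j<2\}$ such that $0\leq f\leq\zeta_j\,d_j^{-2-\beta}$, and such that $f\geq\frac12\,\zeta_j\,d_j^{-2-\beta}$ where $s_j\leq d_j\leq3/2$. Let $G$ be the solution of $-\Delta_{g_j}G=f$ that has zero Neumann data and tends to $1$. By \eqref{Green} and \eqref{zeta},
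\begin{equation}\label{G bounds}
G\geq c\,\zeta_j\,d_j^{-\beta}\quad\text{where }2\,s_j\leq d_j\leq1\qquad\text{and}\qquad1\leq G\leq K\quad\text{where }d_j\geq\tfrac12.
\end{equation}
For the lower bound, integrate over the ball of radius $d_j/2$. By \eqref{zeta}, the metric
$$
\tilde g=G^{\frac2{n-2}}\,g_j
$$
has mass $m_j+o(1)$. Let $\Lambda=\min\{\Lambda_j(d_j),K_j\}$, extended by $K_j$ to $\{d_j\leq2\,s_j\}$. The large constant $K_j$ is chosen below. On $(M_j,\tilde g)$, we consider the operator
$$
\D\psi=D\psi+\lambda\,\psi\cdot e_{n+2}\qquad\text{where}\qquad\lambda=G\,\Lambda.
$$

\emph{Step 3: The estimate.} Let $\iota$ be the unit multiple of $(\operatorname{Id},0)$. In the end, $(U_j\sqrt G)^{-1/\beta}\,\iota$ is harmonic by conformal covariance. It satisfies \eqref{BC} because $N_j$ is the Gauss map. Let $\psi_0$ be this field multiplied by a cut-off function that equals $1$ near infinity.

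Let $\psi=t\,\psi_0+\psi_1$, where $t\in\{0,1\}$ and $\psi_1$ is smooth, has compact support, and satisfies \eqref{BC}. The divergence of the $1$-form $X\mapsto\langle X\cdot\psi,\psi\cdot e_{n+2}\rangle$ is $2\,\langle D\psi,\psi\cdot e_{n+2}\rangle$. Its normal component vanishes since $N_j\perp e_{n+2}$. By the Lichnerowicz formula and \eqref{boundary inequality}, with all quantities computed for $\tilde g$,
\begin{equation}\label{Witten}
\begin{aligned}
&\int|\D\psi|^2+\tfrac12\,k\,\omega\,(m_j+o(1))\,t^2\\
&\qquad\geq\int|\nabla\psi|^2+\int\big(\tfrac14\,R+\lambda^2-|\nabla\lambda|\big)\,|\psi|^2+\frac12\int_{\partial M_j}(H-|dN_j|_{\rm tr})\,|\psi|^2.
\end{aligned}
\end{equation}
The mass term is the flux of $\frac12\,\nabla|t\,\psi_0|^2$ at infinity.

Let $w=\sqrt G\,|\psi|$ and $\hat\lambda=G^{1/\beta}\,\Lambda$. We rewrite the last two integrals in terms of $g_j$. By \eqref{conformal}, their sum is at least
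\begin{equation}\label{potential terms}
\begin{aligned}
&\int\Big(\frac{f}{2\,\beta\,G}+\frac{|\nabla\log G|^2}{4\,\beta}+\hat\lambda^2-\hat\lambda\,|\nabla\log G|-G^{1/\beta}\,|\nabla\Lambda|\Big)\,w^2\\
&\qquad+\frac14\int R(g_j)\,w^2+\frac12\int_{\partial M_j}(H-|dN_j|_{\rm tr})(g_j)\,w^2.
\end{aligned}
\end{equation}
Since $\beta<1$, there is $c_n>0$ such that the second, third, and fourth terms in parentheses add up to at least $2\,c_n\,(|\nabla\log G|^2+\hat\lambda^2)$. By \eqref{profile} and \eqref{G bounds},
$$
G^{1/\beta}\,|\nabla\Lambda|\leq\frac Kj\,\Big(\frac fG+\hat\lambda^2\Big).
$$
Thus, for $j$ large, the right-hand side of \eqref{Witten} is at least the sum of the second line of \eqref{potential terms} and
$$
\mathcal E(\psi)=\int|\nabla\psi|_{\tilde g}^2\,dv(\tilde g)+c_n\int\big(|\nabla\log G|_{g_j}^2+\hat\lambda^2\big)\,w^2\,dv(g_j).
$$

By the Kato inequality, $\int|\nabla w|^2\,dv(g_j)\leq K\,\mathcal E(\psi)$. Since $\|\sigma_j\|\to0$, the part of the second line of \eqref{potential terms} outside $B_j$ is at least $-o(1)\,(\mathcal E(\psi)+t^2)$. Here, we have extended $w-t$ to $M$ as in Appendix \ref{Lipschitz appendix}. By the trace inequality, the part in $B_j$ is at least
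$$
-\frac1j\int|\nabla w|^2-K_j'\int_{\{d_j\leq2\,s_j\}}w^2,
$$
where $K_j'$ does not depend on $K_j$. We choose $K_j$ with $K_j^2\geq j\,K_j'$. Altogether,
\begin{equation}\label{coercive}
(1-o(1))\,\mathcal E(\psi)\leq\int|\D\psi|^2+\tfrac12\,k\,\omega\,(m_j+o(1))\,t^2.
\end{equation}
For $t=0$, the same estimate holds with $(N_j,\lambda)$ replaced by $(-N_j,-\lambda)$, that is, for the adjoint problem.

\emph{Step 4: Solving the equation.} Fix $j$ large. By \eqref{coercive} with $t=0$ and the Sobolev inequality, the completion of the space of fields $\psi_1$ in the norm $\|\D\psi_1\|_{L^2}$ is contained in $H^1_{loc}\cap L^{2n/(n-2)}$. Let $\psi_1$ minimize $\|\D(\psi_0+\psi_1)\|_{L^2}$ in this completion. Then $\phi=\D(\psi_0+\psi_1)\in L^2$ is a weak solution of the homogeneous adjoint problem. By elliptic regularity \cite{BB}, it lies in $H^1_{loc}$ and satisfies the adjoint boundary condition. Hence $\mathcal E(\chi\,\phi)\leq2\int|\nabla\chi|^2\,|\phi|^2$ for every compactly supported smooth function $\chi$. It follows that $\nabla\phi=0$ and, therefore, that $\phi=0$.

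We have found $\psi_j=\psi_0+\psi_1$ with $\D\psi_j=0$. By \eqref{coercive},
\begin{equation}\label{spinor energy}
(1-o(1))\,\mathcal E(\psi_j)\leq\tfrac12\,k\,\omega\,m_j+o(1).
\end{equation}
The left-hand side is non-negative.
\end{proof}

\section{Proof of Theorem \ref{main thm}}

\begin{prop}\label{sequence RPI}
Let $(M_j,g_j,N_j)$ be an admissible sequence with smooth metrics. Suppose that $m_j\to m$ and that $\liminf\A(M_j,g_j)\geq A\geq0$. Then
$$
m\geq\tfrac12\,\Theta(C)^{1/k}\,(A/\omega)^\beta.
$$
\end{prop}

\begin{proof}
By Proposition \ref{pmt}, we may assume that $A>0$. Fix $u_0>1$. For each $j$, we apply Proposition \ref{existence} with $\delta_j\leq1/j$ so small that
$$
\Theta(C_j)\,\omega\,c_{\delta_j}^{-k}\geq u_0^{-k}\,A-o(1).
$$
Let $\hat g_j$ be the deformed metric \eqref{deformation}. These metrics are uniformly equivalent to $g$. By Lemma \ref{curvature lemma} and Lemma \ref{boundary lemma}, the error measure of $(M_j,\hat g_j,N_j)$ is at most $K\,(\sigma_j+\delta_j\,da|_{\Sigma_j})$. Its norm tends to zero.

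The radial change of coordinates in Lemma \ref{mass lemma} preserves $C_j$ and its Gauss map. In the new coordinates, we interpolate on $\{L\leq r\leq2\,L\}$ between $\hat g_j$ and $(1+\frac12\,\hat\mu_j\,r^{2-n})^{4/(n-2)}\,\bar g$. On this annulus, the resulting metric satisfies $R=o(L^{-n})$ and $H-|dN_j|_{\rm tr}=o(L^{1-n})$ as $L\to\infty$. By Lemma \ref{small measures}, the new error has norm at most $1/j$ if $L=L_j$ is large.

We have constructed an admissible sequence with masses $\Theta(C_j)\,\hat\mu_j$. By Proposition \ref{pmt} and Lemma \ref{mass lemma},
$$
0\leq\liminf_{j\to\infty}\Theta(C_j)\,\hat\mu_j\leq m-\tfrac12\,u_0^{2-n}\,\Theta(C)^{1/k}\,(A/\omega)^\beta.
$$
It remains to let $u_0\searrow1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main thm}]
We apply Proposition \ref{sequence RPI} to the sequence from Proposition \ref{reduction}. By Lemma \ref{area lemma}, we may take $A=\A(M,g)$.
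\end{proof}

\section{Capacity and rigidity}\label{rigidity section}

In this section, we assume that $\Sigma$ is a horizon and that equality holds in \eqref{RPI}. Let $(M_j,g_j,N_j)$ be the sequence from Proposition \ref{reduction}.

Let $\varphi$ be the unique minimizer of the Dirichlet energy among functions in $L^{2n/(n-2)}(M)$ that equal $1$ on $\Sigma$. It is continuous, harmonic, and tends to zero at infinity. It has zero Neumann data on the lateral faces, and $0<\varphi<1$ away from $\Sigma$. Let
$$
\mathfrak c=\frac1{(n-2)\,\omega}\int_M|\nabla\varphi|^2.
$$

\begin{lem}\label{capacity lemma}
There holds $m(g)\leq\mathfrak c$.
\end{lem}

\begin{proof}
For $t>0$, let $g^t=(1+t\,\varphi)^{4/(n-2)}\,g$. We claim that
\begin{equation}\label{area expansion}
\A(M,g^t)\geq\big(1+2\,\beta^{-1}\,t-o(t)\big)\,|\Sigma|_g\qquad\text{as }t\searrow0.
\end{equation}
Choose $\Omega_t$ with $\Per(\Omega_t,g^t)\leq\A(M,g^t)+t^2$. Then $\Per(\Omega_t,g)\to|\Sigma|_g$. Since $\Sigma$ is strictly outer-minimizing, $\Omega_t\to\emptyset$ in $L^1_{loc}$. Let $\pi_t$ be the perimeter measure whose total mass is $\Per(\Omega_t,g)$. By lower semicontinuity, $\liminf\int\varphi\,d\pi_t\geq|\Sigma|_g$. Since $\Per(\Omega_t,g^t)\geq|\Sigma|_g+2\,\beta^{-1}\,t\int\varphi\,d\pi_t$, we obtain \eqref{area expansion}.

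Let $\varphi_j$ and $\mathfrak c_j$ be the potential and the capacity for $(M_j,g_j)$. Testing with compactly supported functions shows that $\limsup\mathfrak c_j\leq\mathfrak c$. By lower semicontinuity and uniqueness, $\mathfrak c_j\to\mathfrak c$ and $\varphi_j\to\varphi$ locally uniformly in $M^\circ$.

The metric $(1+t\,\varphi_j)^{4/(n-2)}\,g_j$ has mass $m_j+2\,t\,\mathfrak c_j$. By \eqref{conformal} and since $\partial_\nu\varphi_j\geq0$ on $\Sigma_j$, these metrics form an admissible sequence. By reflection across $T_j$, we have $\varphi_j\in C^{2,\alpha}_{loc}(M_j)$. We may thus make the metrics smooth by a change near $\Sigma_j\cap T_j$ that is arbitrarily small in $C^2$ and conformal. Proposition \ref{sequence RPI}, Lemma \ref{area lemma}, and \eqref{area expansion} give
\[
m(g)+2\,t\,\mathfrak c\geq\tfrac12\,\Theta(C)^{1/k}\,\big(\A(M,g^t)/\omega\big)^\beta\geq(1+2\,t-o(t))\,m(g).\qedhere
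\]
\end{proof}

\begin{lem}\label{Ricci flat}
The metrics $g_+=(1-\varphi/2)^{4/(n-2)}\,g$ and $g_-=(\varphi/2)^{4/(n-2)}\,g$ are Ricci-flat in the interior of $M$.
\end{lem}

\begin{proof}
Let $\psi_j$ be the fields from the proof of Proposition \ref{pmt}. On compact subsets of $M^\circ$, the functions $G$ tend to $1$ in $C^1$ and the potentials $\lambda$ tend to zero. By \eqref{spinor energy} and the Kato and Sobolev inequalities, $\sqrt G\,|\psi_j^+|-1$ and $\sqrt G\,|\psi_j^-|$ are bounded in $L^{2n/(n-2)}$. A subsequence of $\psi_j$ therefore converges weakly in $H^1_{loc}(M^\circ)$ to a solution $\psi$ of $D\psi=0$ on $(M^\circ,g)$. It satisfies \eqref{BC} with $N=N(F)$ on each lateral face $F$ and with $N=e_{n+1}$ on $\Sigma$. In particular, it is smooth on $M^\circ$. With $p_\pm=|\psi^\pm|$,
\begin{equation}\label{limit spinor}
\int_M|\nabla\psi|^2\leq\tfrac12\,k\,\omega\,m(g)\qquad\text{and}\qquad p_+-1,\ p_-\in L^{\frac{2n}{n-2}}(M).
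\end{equation}

The Lichnerowicz formula gives $\frac12\,\Delta p_\pm^2\geq|\nabla\psi^\pm|^2$. On the lateral faces, $(\psi^+,0)$ and $(0,\psi^-)$ satisfy \eqref{BC} separately. Hence $\partial_\nu p_\pm^2\leq0$ there by \eqref{boundary inequality}. On $\Sigma$, we have $p_+=p_-$ and $\partial_\nu(p_+^2+p_-^2)\leq0$.

Given $\varepsilon\in(0,1)$, let $\eta(p)=\max\{p,\varepsilon\}^{-2/k}-1$ for $p\leq1$ and $\eta(p)=0$ for $p\geq1$. We test the two differential inequalities with $\chi\,\eta(p_\pm)$, where $\chi\geq0$ has compact support in $M^\circ$, and add the results. Note that $p\,\eta(p)\leq K\min\{p,|1-p|,1\}$ and that the edges have zero $H^1$-capacity. In view of \eqref{limit spinor}, we may let $\chi\nearrow1$ to obtain
\begin{equation}\label{tested}
\sum_\pm\int_M\Big(\eta(p_\pm)\,|\nabla\psi^\pm|^2+p_\pm\,\eta'(p_\pm)\,|\nabla p_\pm|^2\Big)\leq0.
\end{equation}

Let $\mathcal K_\pm=|\nabla\psi^\pm|^2-\frac nk\,|\nabla p_\pm|^2$. Where $p_\pm>0$, the equation $D\psi^\pm=0$ shows that $\mathcal K_\pm$ is the squared norm of
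\begin{equation}\label{Kato}
X\mapsto\nabla_X\psi^\pm-\frac nk\,X(\log p_\pm)\,\psi^\pm-\frac1k\,X\cdot\nabla\log p_\pm\cdot\psi^\pm.
\end{equation}
In particular, $\mathcal K_\pm\geq0$ almost everywhere. Let $y_\pm=\min\{p_\pm,1\}^\beta$. We add $\int|\nabla\psi|^2$ to both sides of \eqref{tested} and let $\varepsilon\searrow0$. This gives
\begin{equation}\label{chain}
\sum_\pm\int_M\big(\mathcal K_\pm+\beta^{-1}\,|\nabla y_\pm|^2\big)\leq\int_M|\nabla\psi|^2\leq\tfrac12\,k\,\omega\,m(g)\leq\frac1{2\,\beta}\int_M|\nabla\varphi|^2,
\end{equation}
where the last step is Lemma \ref{capacity lemma}.

By the Sobolev inequality, applied to truncations, $1-y_++y_-$ lies in $L^{2n/(n-2)}$. It equals $1$ on $\Sigma$, so its energy is at least that of $\varphi$. On the other hand,
$$
|\nabla y_+|^2+|\nabla y_-|^2=\tfrac12\,|\nabla(y_+-y_-)|^2+\tfrac12\,|\nabla(y_++y_-)|^2.
$$
Thus \eqref{chain} forces $\mathcal K_\pm=0$, $1-y_++y_-=\varphi$, and $y_++y_-=1$. That is, $y_+=1-\varphi/2$ and $y_-=\varphi/2$.

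It follows that $0<p_\pm<1$ and that $g_\pm=p_\pm^{4/k}\,g$. The vanishing of \eqref{Kato} says precisely that $\psi^\pm/p_\pm$ is parallel for $g_\pm$. A metric with a non-zero parallel spinor is Ricci-flat.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigidity thm}]
We have $g_-=V^{-2}\,g_+$ with $V=(2/\varphi-1)^{2/(n-2)}$. By Lemma \ref{Ricci flat} and the conformal transformation law of the Ricci tensor, there is a function $\sigma$ such that, with respect to $g_+$,
$$
\nabla^2V=\sigma\,g_+\qquad\text{and}\qquad|\nabla V|^2=2\,\sigma\,V.
$$
Differentiating the second equation shows that $\sigma$ is constant. It is positive since $V$ is not constant. Let $\varrho=\sqrt{2\,V/\sigma}$ and $\varrho_0=\sqrt{2/\sigma}$. Then $\varrho\geq\varrho_0$ is proper, $\Sigma=\{\varrho=\varrho_0\}$, and
\begin{equation}\label{cone}
\tfrac12\,\nabla^2\varrho^2=g_+,\qquad|\nabla\varrho|=1,\qquad g=\big(1+(\varrho_0/\varrho)^{n-2}\big)^{\frac4{n-2}}\,g_+.
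\end{equation}
These equations bound $d\varrho$ and express the $g$-Hessian of $\varrho$ as a smooth function of $\varrho$ and $d\varrho$. Hence $\varrho$ is smooth up to the corners of $M$. Its gradient is tangent to all lateral faces. The gradient flow identifies $(M,g_+)$ with $([\varrho_0,\infty)\times\Sigma,d\varrho^2+\varrho^2\,\gamma)$ for a metric $\gamma$ on $\Sigma$.

The tangent cone at infinity of $(M,g_+)$ is thus the cone over $(\Sigma,\gamma)$. By \eqref{decay}, it is also $C$. Consequently, $(M,g_+)$ is isometric to $\{x\in C:|x|\geq\varrho_0\}$, with $\varrho=|x|$. By \eqref{cone}, $(M,g)$ is the Schwarzschild cone with $\mu=2\,\varrho_0^{n-2}$.
\end{proof}

\section{Ricci-flat cones}

\begin{proof}[Proof of Theorem \ref{holonomy thm}]
There are no lateral faces and no corners. We take $M_j=M$, $C_j=C$, and $B_j=\emptyset$. The facts in Appendix \ref{Lipschitz appendix} hold on $M$ since $L$ is connected. Flatness of $C$ has been used in only two further places.

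The first is \eqref{flux identity}. Since $\bar g$ is Ricci-flat, the linearization of the scalar curvature at $\bar g$ is again $\Div\mathbb U$. Thus \eqref{flux identity} holds without the boundary terms, and so does Proposition \ref{reduction}.

The second is the choice of $\iota$ in the proof of Proposition \ref{pmt}. We now take $\iota=(\iota^+,0)$, where $\iota^+$ is the tensor product of a unit parallel spinor with a unit linear form on $\mathbb S$. No boundary condition has to be satisfied in the end.

The computations with radial functions in Sections \ref{PDE section} and \ref{deformation section} are valid on every cone. With these changes, the proofs of Theorem \ref{main thm} and Theorem \ref{rigidity thm} apply as written.
\end{proof}

\appendix

\section{Rounding of edges}\label{rounding appendix}

We fix a smooth function $\Psi:\R\to[0,\infty)$ with $\Psi=0$ on $(-\infty,-1]$, $\Psi''>0$ on $(-1,\infty)$, and $\Psi(0)=1$.

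Let $\rho_1$ and $\rho_2$ be smooth functions whose differentials are independent near a compact piece of $E=\{\rho_1=\rho_2=0\}$. Given a $C^1$ metric, let $\nu_i=\nabla\rho_i/|\nabla\rho_i|$ and $\vartheta=\angle(\nu_1,\nu_2)$. Let $N_1$ and $N_2$ be smooth maps to a unit sphere, defined near this piece. The hypersurface
$$
S_\varepsilon=\{\Psi(\rho_1/\varepsilon)+\Psi(\rho_2/\varepsilon)=1\}
$$
agrees with the boundary of $\{\rho_1\leq0,\ \rho_2\leq0\}$ outside a strip of width $O(\varepsilon)$. Its outward normal $\nu$ lies on the arc from $\nu_1$ to $\nu_2$. Let $\phi=\angle(\nu_1,\nu)$. We define $N$ to be the point at the fraction $\phi/\vartheta$ of the shortest arc from $N_1$ to $N_2$. Then $N=N_i$ where $S_\varepsilon$ lies in $\{\rho_i=0\}$. Moreover, $N=\nu$ wherever $N_1=\nu_1$ and $N_2=\nu_2$. Roundings of this type appear in \cite{Gromov,Brendle}.

\begin{lem}\label{rounding}
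Suppose that $\angle(N_1,N_2)\leq\vartheta$ on $E$. Then, on the strip, $H(S_\varepsilon)-|dN|_{\rm tr}$ is bounded below uniformly as $\varepsilon\searrow0$.
\end{lem}

\begin{proof}
Let $\alpha\in[0,\pi/2]$ be the angle of the normal of the convex plane curve $\{\Psi(t_1)+\Psi(t_2)=1\}$ at $(\rho_1,\rho_2)/\varepsilon$. Then $\nu$ is a positive multiple of $\cos\alpha\,\nabla\rho_1+\sin\alpha\,\nabla\rho_2$. Thus $\phi$ is a fixed $C^1$ function of the position and of $\alpha$, and $\partial_\alpha\phi>0$.

The function $\alpha$ is constant on the fibers of $(\rho_1,\rho_2)$. By convexity, it is non-decreasing as we cross the strip from the first face to the second. Moreover, $|d\alpha|=O(1/\varepsilon)$. Differentiating $\nu$ and $N$, we obtain
$$
H(S_\varepsilon)=\partial_\alpha\phi\,|d\alpha|+O(1)\qquad\text{and}\qquad|dN|_{\rm tr}=\frac{\angle(N_1,N_2)}{\vartheta}\,\partial_\alpha\phi\,|d\alpha|+O(1).
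$$
It remains to note that $\angle(N_1,N_2)\leq\vartheta+O(\varepsilon)$ on the strip.
\end{proof}

\section{Analysis on uniformly Lipschitz domains}\label{Lipschitz appendix}

Let $\langle x\rangle$ be a smooth positive function on $M$ that equals $|x|$ in the end. We consider connected domains $M'\subset M$ that are homeomorphic to $M$ and, outside a fixed compact set, coincide with a convex cone close to $C$. We call a family of such domains \emph{uniformly Lipschitz} if there is $c>0$ such that, in the ball of radius $c\,\langle x\rangle$ around each boundary point $x$, the domain lies on one side of a graph with Lipschitz constant $1/c$. For metrics uniformly equivalent to $g$, the following standard facts hold with uniform constants; see \cite[Chapter VI]{Stein} and \cite{GSC}.
\begin{itemize}
\item[$\circ$] Compactly supported functions on $M'$ extend to $M$ with comparable Dirichlet energy.
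\item[$\circ$] The relative isoperimetric inequality and the Sobolev inequality $\|w\|_{L^{2n/(n-2)}}\leq K\,\|\nabla w\|_{L^2}$ hold. So do the trace inequalities
$$
\|w\|_{L^{2k/(n-2)}(\partial M')}\leq K\,\|\nabla w\|_{L^2}\qquad\text{and}\qquad\int_{\partial M'}|w|\leq K\int_{M'}\big(|\nabla w|+\langle x\rangle^{-1}\,|w|\big).
$$
\item[$\circ$] Balls have Euclidean volume growth and satisfy the Poincar\'e inequality. Consequently, the Neumann Green's function $\mathcal G$ satisfies
\begin{equation}\label{Green}
c\,\dist(x,y)^{2-n}\leq\mathcal G(x,y)\leq K\,\dist(x,y)^{2-n}.
\end{equation}
\end{itemize}

\begin{lem}\label{small measures}
The area measure of a subset of $\partial M'$ of area $A$ has norm at most $K\,(A+A^{1/k})$. If $d=\min\{|x|,\dist(\,\cdot\,,Z)\}$ and $L$ is large, then the restriction of $d^{-2}\,dv+d^{-1}\,da|_{\partial M'}$ to $M'\cap\{L/2\leq|x|\leq3\,L\}$ has norm at most $K\,L^{n-2}$.
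\end{lem}

\begin{proof}
The first claim follows from H\"older's inequality and the first trace inequality.

In the end, $Z$ is contained in finitely many linear subspaces of codimension at least $3$. We extend a function $w$ from the larger annulus $M'\cap\{L/4\leq|x|\leq4\,L\}$ to $\R^n$ and apply Hardy's inequality for each of these subspaces. We also apply the second trace inequality to a cut-off of $w^2/d$. This bounds the integral of $w^2$ against the given measure by
$$
K\int_{M'\cap\{L/4\leq|x|\leq4\,L\}}\big(|\nabla w|^2+L^{-2}\,w^2\big).
$$
For $w=1$, this is at most $K\,L^{n-2}$. For $w$ with compact support, it is at most $K\int_M|\nabla w|^2$ by the Sobolev inequality.
\end{proof}

\end{document}
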